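\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,bm,esint,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Dom}{\mathsf{D}}
\newcommand{\bU}{\mathbf{U}}
\renewcommand{\vec}[1]{\bm{#1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ud}{\,\mathrm{d}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Gaussian Bounds Imply a Bounded $H^\infty$-Calculus}
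\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 47A60; Secondary: 35J40, 35K35, 42B25, 46E35}
\keywords{anisotropic, boundary value problem, functional calculus, Gaussian bound, intersection representation, maximal regularity, measurable coefficients, quadratic estimate}

\begin{abstract}
We prove that a sectorial operator on $L_2(\Omega;\C^N)$ has a bounded $H^\infty$-calculus as soon as its resolvent decays off the diagonal, improves integrability and is locally compact, uniformly with respect to a group of anisotropic dilations. No accretivity, cancellation or kernel regularity is assumed. In particular, a Gaussian upper bound for a semigroup implies by itself a bounded $H^\infty$-calculus on $L_p$, $1<p<\infty$, without the $L_2$-hypothesis in the theorems of Duong--Robinson and Duong--McIntosh. The result applies to boundary value problems of Lopatinskii--Shapiro type with merely continuous top order coefficients, and to sectorial elliptic and parabolic systems with bounded measurable coefficients.
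\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The $L_q$-$L_p$-theory of parabolic boundary value problems \cite{DHP03,DHP07} has a function space side and an operator side. On the function space side one identifies anisotropic spaces with intersections of spaces that measure regularity in time and in space separately. Lindemulder \cite[Theorem~1.1]{Lin21} obtained the representation
\begin{equation}\label{eq:IR}
F^{s,(a,b)}_{(p,q),r}(\R^n\times\R)=\F^{s/b}_{q,r}(\R;L_p(\R^n))\cap L_q(\R;F^{s/a}_{p,r}(\R^n))
\end{equation}
for $a,b,s>0$, $p,q\in(1,\infty)$ and $r\in[1,\infty]$. On the operator side one needs to know that such spaces are the ones attached to the differential operator at hand. This link is provided by a bounded $H^\infty$-calculus. It identifies the domains of fractional powers with complex interpolation spaces and, for angles below $\pi/2$, it yields deterministic and stochastic maximal regularity, see \cite{DHP03,Haa06,NVW12}. Sectoriality alone does not imply it, not even on a Hilbert space (see the survey \cite{Fac14}).

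For differential operators, sectoriality usually comes together with kernel bounds. On the one hand, Gaussian bounds for an analytic semigroup suffice for maximal regularity \cite{CD00,HP97}; see \cite{Kun08} for related results on non-divergence operators with measurable coefficients. On the other hand, for the $H^\infty$-calculus such bounds have served as a means of extrapolation. The theorems of Duong\&Robinson \cite{DR96}, Duong\&McIntosh \cite{DM99} and Blunck\&Kunstmann \cite{BK03} carry the calculus from $L_2$ to $L_p$, and assume it on $L_2$.

For accretive operators this assumption is automatic. For other operators it is the main difficulty. It has been verified through regularity of the coefficients \cite{DDHPV04,DS97,DY02,KKW06,See71}, or through Carleson measure arguments adapted to the algebraic form of the operator, as in the work around the Kato square root problem \cite{AKM06,HMP08}. Already the case of $-b\Delta$ with $b$ bounded and strictly accretive, treated in \cite{MN00}, is closely tied to the Cauchy integral on Lipschitz curves.

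We show that the assumption on $L_2$ is superfluous. Our main result, Theorem~\ref{thm:main}, concerns an axiomatically defined class of anisotropic operators (see Section~\ref{sec:def}). The following theorem is a special case.

\begin{theorem}\label{thm:intro:Gauss}
Let $\Omega\subset\R^d$ be measurable and $m\in(1,\infty)$. Let $-A$ generate a $C_0$-semigroup on $L_2(\Omega;\C^N)$ that is given by kernels $k_s$ with
\[
|k_s(x,y)|\le Cs^{-d/m}\exp\Big(-c\Big(\frac{|x-y|^m}{s}\Big)^{\frac1{m-1}}\Big),\qquad s>0,\ \text{a.e. }x,y\in\Omega,
\]
for some $C,c>0$. Then $A$ has a bounded $H^\infty$-calculus on $L_p(\Omega;\C^N)$ for every $p\in(1,\infty)$.
\end{theorem}

Here and below the calculus is obtained for every angle larger than the angle of sectoriality of $A$ on $L_2$.

Let us next consider boundary value problems. Let $\Omega\subset\R^d$ be a bounded Lipschitz domain, let $m\in\N_1$, and let
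\[
\mathcal A=\sum_{|\alpha|\le m}c_\alpha\partial^\alpha,\qquad \mathcal B_j=\sum_{|\alpha|\le m_j}b_{j\alpha}\partial^\alpha\quad(j=1,\ldots,\ell),
\]
with $m_j<m$, $c_\alpha\in L_\infty(\Omega;\C^{N\times N})$ and $b_{j\alpha}\in W^{m-m_j}_\infty(\Omega;\C^{1\times N})$. We say that $(\mathrm E_p)$ holds if, for all $\lambda>0$, $f\in L_p(\Omega;\C^N)$ and $g_j\in W_p^{m-m_j}(\Omega)$, the problem
\[
\lambda u+\mathcal Au=f\ \text{ in }\Omega,\qquad \mathcal B_ju=g_j\ \text{ on }\partial\Omega\quad(j=1,\ldots,\ell)
\]
has a unique solution $u\in W^m_p(\Omega;\C^N)$ and, uniformly in $\lambda$,
\[
\lambda\norm u_p+\norm u_{W^m_p}\lesssim\norm f_p+\sum_{j=1}^\ell\big(\norm{g_j}_{W_p^{m-m_j}}+\lambda^{1-m_j/m}\norm{g_j}_p\big).
\]

\begin{theorem}\label{thm:intro:BVP}
Suppose that $(\mathrm E_p)$ holds for all $p$ in an open interval $I\subset(1,\infty)$ containing $2$. Then, for every $p\in I$, the realization of $\mathcal A$ with domain
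\[
\{u\in W^m_p(\Omega;\C^N):\mathcal B_ju=0\text{ on }\partial\Omega,\ j=1,\ldots,\ell\}
\]
has a bounded $H^\infty$-calculus on $L_p(\Omega;\C^N)$.
\end{theorem}

Condition $(\mathrm E_p)$ is the classical resolvent estimate. After a shift it holds for parameter-elliptic problems of Lopatinskii--Shapiro type with continuous top order coefficients (see Example~\ref{ex:DHP}). For these problems maximal regularity was proved in \cite{DHP03}, whereas the $H^\infty$-calculus was obtained in \cite{DDHPV04,KKW06} for H\"older continuous top order coefficients. For finite systems on bounded domains, Theorem~\ref{thm:intro:BVP} closes this gap.

On the full space a hypothesis on $L_2$ is enough, and we can allow any anisotropy. Let $\vec a\in[1,\infty)^d$ and $m>0$ with $m/a_j\in\N_1$ for all $j$. Let $W_p^{m,\vec a}$ be the space of all $u$ with $\partial^\alpha u\in L_p$ whenever $\vec a\cdot\alpha\le m$.

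\begin{theorem}\label{thm:intro:Rd}
Let $\mathcal A=\sum_{\vec a\cdot\alpha\le m}c_\alpha\partial^\alpha$ with $c_\alpha\in L_\infty(\R^d;\C^{N\times N})$. Suppose that $\mathcal A$ with domain $W_2^{m,\vec a}$ is sectorial and invertible on $L_2(\R^d;\C^N)$. Then, for all $p$ in a neighbourhood of $2$, $\mathcal A$ with domain $W_p^{m,\vec a}$ is invertible and has a bounded $H^\infty$-calculus on $L_p(\R^d;\C^N)$.
\end{theorem}

This includes parabolic systems whose coefficients are measurable in space and time. The domains of their fractional powers are then intersection spaces of the form \eqref{eq:IR} (see Corollary~\ref{cor:IR}).

Let us describe the proof. At a given location and scale we would like to replace $f$ by a function $u$ that is almost annihilated by $A$, in such a way that $f-u$ is orthogonal to the functions annihilated by $A^*$. This is an oblique projection, and the task is to sum the squares of its changes over all scales. We realize it as the value $\nu=-1$ in a family of linear problems depending on a parameter $\nu$. For $\nu=1,2,\ldots$ these are convex minimization problems, and the sum telescopes. We then show that the solutions for $\nu=1,\ldots,n$ are linearly dependent up to a square summable error, for some fixed $n$. Such a relation allows us to pass to $\nu=-1$ by rational interpolation.

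The idea of combining convexity with rational dependence on a parameter is due to Culiuc\&Treil \cite{CT19}, who used it for the matrix weighted Carleson embedding theorem. There the dimension is finite from the outset. Comparing Gram determinants across scales to limit the number of independent solutions goes back to Colding\&Minicozzi \cite{CM97}. Our exponential weights are those of Davies \cite{Dav95}, and letting their centres perform a random walk is in the spirit of the heat flow method of \cite{PV02}. The argument is a Hilbert space argument, and it does not cover operators that are sectorial on $L_p$ only for $p$ away from $2$.

\subsection*{Overview.}
\begin{itemize}
\item \emph{Section~\ref{sec:prelim}}: We recall what is needed on anisotropy, sectorial operators and good-$\lambda$ inequalities.
\item \emph{Section~\ref{sec:def}}: We introduce the class $\mathcal L(\vec a,m)$ in Definition~\ref{def:L} and show that it contains the generators of semigroups with Gaussian bounds.
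\item \emph{Section~\ref{sec:QE}}: We prove the quadratic estimate, Theorem~\ref{thm:QE}, which is the core of the paper.
\item \emph{Section~\ref{sec:FC}}: We deduce Theorem~\ref{thm:main} and the three theorems above.
\item \emph{Section~\ref{sec:IR}}: We identify the fractional domains of parabolic systems.
\end{itemize}

\subsection*{Notation and convention.}
We put $\N=\{0,1,2,\ldots\}$, $\N_1=\N\setminus\{0\}$ and $\Sigma_\theta=\{z\in\C\setminus\{0\}:|\arg z|<\theta\}$. We fix $N\in\N_1$ and a measurable set $\Omega\subset\R^d$, and abbreviate $L_p=L_p(\Omega;\C^N)$, with norm $\norm{\,\cdot\,}_p$. Functions on $\Omega$ are extended by zero. The norm of an operator from $L_p$ to $L_q$ is $\norm{\,\cdot\,}_{p\to q}$. The relation $a\lesssim b$ stands for $a\le Cb$ with a constant $C$ that does not depend on the functions, points and scales involved, and $a\eqsim b$ stands for $a\lesssim b\lesssim a$.

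\section{Preliminaries}\label{sec:prelim}

\subsection{Anisotropy}

Given $\vec a\in[1,\infty)^d$, we put
\[
\delta_tx:=(t^{a_1}x_1,\ldots,t^{a_d}x_d),\qquad \rho(x):=\max_j|x_j|^{1/a_j},\qquad Q:=a_1+\ldots+a_d.
\]
Then $\rho(x-y)$ is a metric and $\rho(\delta_tx)=t\rho(x)$. Balls $B(x,t)$, distances and the uncentred maximal operator $\mathcal M$ refer to this metric. The ball $B(x,t)$ is a box of measure $2^dt^Q$. Up to a null set, $\R^d$ is the disjoint union of the balls $B(x_i,t)$ with $x_i\in\delta_t(2\Z^d)$. We call this the \emph{grid at scale $t$}.

\subsection{Sectorial operators}

A general reference is \cite{Haa06}. A closed densely defined operator $A$ on $L_2$ is \emph{sectorial} if, for some $\theta\in(0,\pi)$, its spectrum lies in $\overline{\Sigma_\theta}$ and $z(z-A)^{-1}$ is uniformly bounded for $z\notin\overline{\Sigma_\theta}$. The infimum of these $\theta$ is $\omega(A)$. The space $H_0^\infty(\Sigma_\theta)$ consists of the holomorphic $\phi$ on $\Sigma_\theta$ that are $O(\min\{|z|^s,|z|^{-s}\})$ for some $s>0$. For $\omega(A)<\theta'<\theta$ and such $\phi$,
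\[
\phi(A):=\frac1{2\pi i}\int_{\partial\Sigma_{\theta'}}\phi(z)(z-A)^{-1}\ud z.
\]
We say that $A$ has a \emph{bounded $H^\infty$-calculus on $L_p$} if, for every $\theta\in(\omega(A),\pi)$,
\begin{equation}\label{eq:calculus}
\norm{\phi(A)f}_p\lesssim\norm\phi_\infty\norm f_p,\qquad\phi\in H_0^\infty(\Sigma_\theta),\ f\in L_2\cap L_p.
\end{equation}
Suppose that $A_p$ is a sectorial operator on $L_p$ whose resolvent is consistent with that of $A$ on the negative axis. Then \eqref{eq:calculus} for $\phi(z)=\frac\lambda{\lambda-z}-\frac{|\lambda|}{|\lambda|+z}$ and the resolvent identity show that $\omega(A_p)\le\omega(A)$. So \eqref{eq:calculus} is the boundedness of the calculus of $A_p$ in the usual sense.

\begin{lemma}[McIntosh \cite{McI86}]\label{lem:McIntosh}
Let $A$ be sectorial on $L_2$, $M\in\N_1$ and $\psi(z)=z^M(1+z)^{-2M}$. If
\begin{equation}\label{eq:QE}
\int_0^\infty\norm{\psi(sA)f}_2^2\,\frac{\mathrm ds}s\lesssim\norm f_2^2,\qquad f\in L_2,
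\end{equation}
and the same holds for $A^*$, then $A$ has a bounded $H^\infty$-calculus on $L_2$.
\end{lemma}
\begin{proof}
Up to a constant factor, $\phi(A)$ equals $\int_0^\infty\psi(sA)\,[\phi\,\psi(s\,\cdot)](A)\,\psi(sA)\frac{\mathrm ds}s$. The middle factor has norm $\lesssim\norm\phi_\infty$, so the Cauchy--Schwarz inequality applies.
\end{proof}

\subsection{A good-$\lambda$ inequality}

The following is a special case of a theorem of Auscher\&Martell \cite[Theorem~3.1 and Section~5]{AM07}.

\begin{lemma}\label{lem:goodlambda}
Let $1\le p<q\le\infty$ and let $F,G\ge0$ be measurable on $\R^d$, with $F$ integrable. Suppose that on every ball $B$ we have $F\le G_B+H_B$ with $G_B,H_B\ge0$ and
\[
\fint_BG_B\le\inf_BG,\qquad\Big(\fint_BH_B^q\Big)^{1/q}\le C\inf_B\mathcal MF.
\]
Then $\norm F_p\lesssim\norm G_p$, with a constant depending only on $\vec a$, $p$, $q$ and $C$.
\end{lemma}

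\section{Definitions and Basic Properties}\label{sec:def}

Fix $\vec a\in[1,\infty)^d$ and $m>0$. For a sectorial operator $A$ on $L_2$ we write
\[
R_t:=(1+t^mA)^{-1},\qquad t>0.
\]
Let $r\in[2,\infty]$. A family $(S_t)_{t>0}$ of bounded operators on $L_2$ satisfies \emph{$L_2$-$L_r$ off-diagonal bounds}, with rate $\kappa>0$, if
\[
\norm{1_{B(x,t)}S_t1_{B(y,t)}}_{2\to r}\lesssim t^{Q/r-Q/2}e^{-\kappa\rho(x-y)/t},\qquad x,y\in\R^d,\ t>0.
\]
By H\"older's inequality these bounds persist when $r$ is decreased.

\begin{definition}\label{def:L}
We define $\mathcal L(\vec a,m)$ as the class of all sectorial operators $A$ on $L_2$ with the following two properties.
\begin{enumerate}[(a)]
\item For some $r>2$, both $(R_t)_{t>0}$ and $(R_t^*)_{t>0}$ satisfy $L_2$-$L_r$ off-diagonal bounds.
\item For every $\eta>0$ there is $n\in\N$ such that each of the operators $1_{B(x,t)}R_t1_{B(y,t)}$, $x,y\in\R^d$, $t>0$, lies within $\eta$ of an operator of rank at most $n$ in the norm $\norm{\,\cdot\,}_{2\to2}$.
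\end{enumerate}
\end{definition}

Note that this class is closed under taking adjoints.

\begin{example}\label{ex:Gauss}
Let $m>1$ and put $g_{s,c}(x):=s^{-Q/m}\exp(-c(\rho(x)^m/s)^{1/(m-1)})$. Let $-A$ generate a $C_0$-semigroup on $L_2$ with kernels $|k_s(x,y)|\lesssim g_{s,c}(x-y)$. This semigroup is bounded, so $A$ is sectorial, and
\[
R_t^n=\frac1{(n-1)!}\int_0^\infty\sigma^{n-1}e^{-\sigma}e^{-\sigma t^mA}\ud\sigma.
\]
As $z\le(z^m/\sigma)^{1/(m-1)}+\sigma$ for $z,\sigma>0$, there is $\kappa>0$ with
\[
e^{-\sigma}|k_{\sigma t^m}(x,y)|\lesssim e^{-\sigma/2}e^{-\kappa\rho(x-y)/t}g_{\sigma t^m,c/2}(x-y).
\]
Convolution with $g_{s,c/2}$ has norm $\lesssim s^{-\frac Qm(\frac12-\frac1r)}$ from $L_2$ to $L_r$. Hence $(R_t^n)_t$ and its adjoint family satisfy $L_2$-$L_r$ off-diagonal bounds whenever $\frac Qm(\frac12-\frac1r)<n$. This gives (a), and it allows $r=\infty$ for large $n$.

In the integral for $R_t$, the part $\sigma<\eta$ has norm $\lesssim\eta$. The remaining part has a kernel bounded by $C_\eta t^{-Q}$, so its compressions to pairs of balls of radius $t$ have uniformly bounded Hilbert--Schmidt norms. This gives (b). Therefore $A\in\mathcal L(\vec a,m)$.
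\end{example}

\begin{lemma}\label{lem:Davies}
Let $(S_t)_{t>0}$ satisfy $L_2$-$L_r$ off-diagonal bounds with rate $\kappa$. Let $t>0$, $\gamma\in(0,\kappa/2]$, and let $\varphi:\R^d\to\R$ satisfy $|\varphi(x)-\varphi(y)|\le\gamma\rho(x-y)/t$. Then, with constants independent of $t$, $\gamma$ and $\varphi$,
\[
\norm{e^\varphi S_te^{-\varphi}}_{2\to r}\lesssim t^{Q/r-Q/2},\qquad\norm{e^\varphi S_te^{-\varphi}-S_t}_{2\to2}\lesssim\gamma.
\]
Here $e^\varphi S_te^{-\varphi}$ is initially defined on functions of bounded support.
\end{lemma}
\begin{proof}
Let $B_i=B(x_i,t)$ be the grid at scale $t$ and $d_{ij}:=\rho(x_i-x_j)/t$. Subtracting $\varphi(x_j)$ from $\varphi$ does not change the operator, and then $|\varphi|\le\gamma$ on $B_j$ and $|\varphi|\le\gamma(d_{ij}+1)$ on $B_i$. So the $(i,j)$-blocks of the two operators have norms at most a constant times
\[
t^{Q/r-Q/2}e^{-\kappa d_{ij}/2}\qquad\text{and}\qquad\gamma(d_{ij}+2)e^{-\kappa d_{ij}/2},
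\]
respectively. Now use Schur's test and $\ell_2\hookrightarrow\ell_r$.
\end{proof}

The next proposition is a variant of the extrapolation theorems in \cite{BK03,DM99}. We include the standard proof because we do not assume that $\omega(A)<\pi/2$.

\begin{proposition}\label{prop:extrapolation}
Let $A\in\mathcal L(\vec a,m)$ have a bounded $H^\infty$-calculus on $L_2$. If $(R_t^n)_{t>0}$ satisfies $L_2$-$L_q$ off-diagonal bounds for some $n\in\N_1$ and $q\in(2,\infty]$, then $A$ has a bounded $H^\infty$-calculus on $L_p$ for all $p\in(2,q)$.
\end{proposition}
\begin{proof}
Let $\omega(A)<\theta''<\theta'<\theta<\pi$. For Borel sets $E_1,E_2$ at distance $\delta$, Lemma~\ref{lem:Davies} with $\varphi=\frac\kappa{2t}\operatorname{dist}(\,\cdot\,,E_2)$ gives
\begin{equation}\label{eq:complexOD}
\norm{1_{E_1}z(z-A)^{-1}1_{E_2}}_{2\to2}\lesssim\exp(-c\delta|z|^{1/m})
\end{equation}
for $z=-t^{-m}$. The operator on the left is bounded and holomorphic outside $\overline{\Sigma_{\theta''}}$. Applying the two-constants theorem in the regions $\{\sigma/2<|z|<2\sigma,\ \theta''<\pm\arg z<\pi\}$, we obtain \eqref{eq:complexOD} on $\partial\Sigma_{\theta'}$ with a smaller $c>0$.

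Let $\phi\in H_0^\infty(\Sigma_\theta)$ with $\norm\phi_\infty\le1$, let $f\in L_2\cap L_p$, and put $F:=|\phi(A)f|^2$. Fix an integer $K>Q/(2m)$. For a ball $B=B(x,t)$ put
\[
\Phi:=(1-R_t^n)^K,\qquad G_B:=2|\phi(A)\Phi f|^2,\qquad H_B:=2|(1-\Phi)\phi(A)f|^2.
\]
Since $1-\Phi$ is a linear combination of $R_t^n,\ldots,R_t^{nK}$, Lemma~\ref{lem:Davies} with $\varphi=-\gamma\rho(\,\cdot\,-x)/t$ and small $\gamma$ yields $(\fint_BH_B^{q/2})^{2/q}\lesssim\inf_B\mathcal MF$.

Let $f_0$ be the restriction of $f$ to $B(x,2t)$ and $f_j$, $j\ge1$, its restriction to $B(x,2^{j+1}t)\setminus B(x,2^jt)$. Then $\norm{\phi(A)\Phi f_0}_2\lesssim\norm{f_0}_2$. For $j\ge1$, by \eqref{eq:complexOD},
\[
\norm{1_B\phi(A)\Phi f_j}_2\lesssim\norm{f_j}_2\int_0^\infty(t^m\sigma)^Ke^{-c2^{j-1}t\sigma^{1/m}}\frac{\mathrm d\sigma}\sigma\lesssim2^{-jmK}\norm{f_j}_2.
\]
Hence $\fint_BG_B\lesssim\inf_B\mathcal M(|f|^2)$. Lemma~\ref{lem:goodlambda} now gives $\norm F_{p/2}\lesssim\norm{\mathcal M(|f|^2)}_{p/2}\lesssim\norm f_p^2$.
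\end{proof}

\section{Quadratic Estimates}\label{sec:QE}

Throughout this section $A\in\mathcal L(\vec a,m)$ and $f\in L_2$. We let Definition~\ref{def:L}(a) hold with exponent $r\in(2,8]$ and rate $\kappa$.

\subsection{Some notation}

Put $C_1:=e\,32^Q$ and fix $M\in\N_1$ with
\begin{equation}\label{eq:M}
C_18^{-2mM}\le\tfrac1{16}.
\end{equation}
Let $\varepsilon\in(0,\kappa/2]$. Its value will be fixed in Lemma~\ref{lem:inverse}, after which constants may depend on it. Let $t_0>0$ be arbitrary and $t_k:=8^{-k}t_0$, $k\in\N$. No constant will depend on $t_0$.

\subsubsection{A random walk}
Let $\pi_k$ be the probability density on $\R^d$ proportional to $e^{-\varepsilon\rho(x)/t_k}$. By the triangle inequality and by scaling,
\begin{equation}\label{eq:pi}
\pi_k(x-z)\le e^{\varepsilon\rho(z)/t_k}\pi_k(x),\qquad\int e^{s\varepsilon\rho(x)/t_k}\pi_k(x)\ud x=(1-s)^{-Q}\quad(s<1).
\end{equation}
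Let $(Y_k)_k$ be a random walk whose steps $Y_{k+1}-Y_k$ are independent with densities $\pi_k$. We write $\E_{k,y}$ for the expectation when the walk starts at $Y_k=y$. Stopping times refer to the natural filtration $(\mathcal F_k)_k$.

The limit $Y_\infty$ exists almost surely. Let $w_k$ be the density of $Y_\infty-Y_k$, so that $w_k=\pi_k*w_{k+1}$. From \eqref{eq:pi} and $\prod_{i\ge1}(1-8^{-i})\ge\frac12$ we get
\begin{gather}
\int e^{\varepsilon\rho(x)/t_k}w_{k+1}(x)\ud x\le2^Q,\qquad2^{-Q}\pi_k\le w_k\le2^Q\pi_k,\label{eq:w}\\
|\log w_k(x)-\log w_k(z)|\le\varepsilon\rho(x-z)/t_k.\label{eq:logw}
\end{gather}
Since $\pi_{k+1}\le8^Q\pi_k$, it follows that
\begin{equation}\label{eq:short}
w_{k+1}(\,\cdot\,-y')\le C_1w_k(\,\cdot\,-y)\qquad\text{if }\rho(y-y')\le t_k/\varepsilon.
\end{equation}

\subsubsection{Weighted spaces}
For measurable $g:\Omega\to\C^N$ we put
\[
\norm g_{k,y}^2:=\int_\Omega|g(x)|^2w_k(x-y)\ud x.
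\]
By \eqref{eq:logw} these are equivalent Hilbert norms on a space $H_k$, and they depend continuously on $y$. The space $L_2$ is dense in $H_k$, and $H_k\subset H_{k+1}$. Moreover,
\begin{equation}\label{eq:martingale}
\norm g_{j,Y_j}^2=\E\big(|g(Y_\infty)|^2\,\big|\,\mathcal F_j\big),\qquad\int\norm g_{k,y}^2\ud y=\norm g_2^2.
\end{equation}
By Lemma~\ref{lem:Davies} and \eqref{eq:logw}, the operators $R_t$ and $R_t^*$ with $t\le t_k$ extend to $(H_k,\norm{\,\cdot\,}_{k,y})$, with bounds independent of $t$, $k$, $y$ and $\varepsilon$. We keep the same symbols for the extensions. Adjoints with respect to weighted norms are denoted by $\dagger$.

Let $\Gamma_k$ and $\Gamma_k'$ be the closures in $H_k$ of $(t_k^mA)^M$ and $(t_k^mA^*)^M$, with domains $\mathcal D_k$ and $\mathcal D_k'$. These closures exist. Indeed, if $u_i\to0$ and $A^Mu_i\to v$ in $H_k$, then $R_t^Mv=\lim_it^{-mM}(1-R_t)^Mu_i=0$ for $t\le t_k$, while $R_t^Mv\to v$ as $t\to0$. Note that $\Gamma_{k+1}=8^{-mM}\Gamma_k$ on $\mathcal D_k\subset\mathcal D_{k+1}$.

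Fix real polynomials $P_0,P_1$ with $z^MP_0(z)+(1-z)^MP_1(z)=1$. With $R=R_{t_k}$ we have $\Gamma_kR^M=(1-R)^M$ on $H_k$ and $R^M\Gamma_k=(1-R)^M$ on $\mathcal D_k$. Therefore
\begin{equation}\label{eq:Bezout}
u=R^MP_0(R)u+R^MP_1(R)\Gamma_ku,\qquad u\in\mathcal D_k.
\end{equation}
In particular, there is a linear map $u\mapsto v$ from $\mathcal D_k$ to $H_k$ with
\begin{equation}\label{eq:uRv}
u=Rv,\qquad\norm v_{k,y}\lesssim\norm u_{k,y}+\norm{\Gamma_ku}_{k,y}.
\end{equation}
The same statements hold for $\Gamma_k'$, $\mathcal D_k'$ and $R^*$.

We put $V_k:=\mathcal D_k\oplus\mathcal D_k'$ and, for $U=(u,u')\in V_k$,
\[
[U]_{k,y}^2:=\norm{\Gamma_ku}_{k,y}^2+\norm{\Gamma_k'u'}_{k,y}^2,\qquad\tn U_{k,y}^2:=\norm u_{k,y}^2+\norm{u'}_{k,y}^2+[U]_{k,y}^2.
\]
By \eqref{eq:martingale}, $(\tn U_{j,Y_j}^2)_{j\ge k}$ is a supermartingale for each fixed $U\in V_k$. For a linear map $\bU:\C^n\to V_k$ we write $\tn\bU_{k,y}$ for its Hilbert--Schmidt norm.

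\subsubsection{A family of local problems}
Define $J:V_k\to H_k$ by $J(u,u'):=u+u'$, and let $\Pi(u,u'):=(0,u')$. Taking adjoints with respect to $\tn{\,\cdot\,}_{k,y}$ and $\norm{\,\cdot\,}_{k,y}$, we put
\[
T_{k,y}(\nu):=J^\dagger J+1+(\nu-1)\Pi,\qquad U_{k,y}(\nu):=T_{k,y}(\nu)^{-1}J^\dagger f,
\]
for those $\nu\in\C$ for which the inverse exists. It exists for $\nu\ge1$, and then $U_{k,y}(\nu)$ is the minimizer on $V_k$ of
\[
\mathcal E^\nu_{k,y}(U):=\norm{f-JU}_{k,y}^2+\tn U_{k,y}^2+(\nu-1)\tn{\Pi U}_{k,y}^2.
\]
We denote the minimum by $\beta_k^\nu(y)$. By Lemma~\ref{lem:inverse} below, the inverse also exists for $\nu$ near $-1$. In both cases $y\mapsto U_{k,y}(\nu)\in V_k$ is continuous, which takes care of measurability. Finally, we put
\[
e_k^\nu(y):=[U_{k,y}(\nu)]_{k,y}^2+\int\tn{U_{k+1,y'}(\nu)-U_{k,y}(\nu)}_{k+1,y'}^2\,\pi_k(y'-y)\ud y'.
\]

\subsection{Statements of the results}\label{subsec:results}

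\begin{theorem}\label{thm:QE}
Every $A\in\mathcal L(\vec a,m)$ satisfies the quadratic estimate \eqref{eq:QE}, with $M$ as in \eqref{eq:M}.
\end{theorem}

We will see that it suffices to bound $\sum_k\int e_k^{-1}(y)\ud y$. This is done in the following three propositions.

\begin{proposition}\label{prop:convex}
Let $\nu\ge1$. Then $\sum_{k}\int e_k^\nu(y)\ud y\le2\norm f_2^2$. Moreover, for bounded stopping times $\sigma\le\tau$,
\begin{equation}\label{eq:stopping}
\E_{0,y}\tn{U_{\tau,Y_\tau}(\nu)-U_{\sigma,Y_\sigma}(\nu)}_{\tau,Y_\tau}^2\le\E_{0,y}\big(\beta^\nu_\sigma(Y_\sigma)-\beta^\nu_\tau(Y_\tau)\big).
\end{equation}
\end{proposition}

For $n\in\N_1$ we define $\bU_{k,y}:\C^n\to V_k$ and its smallest singular value by
\[
\bU_{k,y}\zeta:=\sum_{\nu=1}^n\zeta_\nu U_{k,y}(\nu),\qquad\mu_k(y):=\min_{|\zeta|=1}\tn{\bU_{k,y}\zeta}_{k,y}.
\]

\begin{proposition}\label{prop:dependence}
There is $n\in\N_1$, independent of $f$ and $t_0$, such that
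\[
\sum_{k=0}^\infty\int\mu_k(y)^2\ud y\lesssim\norm f_2^2.
\]
\end{proposition}

\begin{proposition}\label{prop:interpolation}
For this $n$ and all $k\in\N$ and $y\in\R^d$,
\[
e_k^{-1}(y)\lesssim\mu_k(y)^2+\sum_{\nu=1}^ne_k^\nu(y).
\]
\end{proposition}

\subsection{Some lemmas}

\begin{lemma}\label{lem:inverse}
If $\varepsilon$ is small enough, then there is $\varrho_0\in(0,1)$ such that $T_{k,y}(\nu)$ is invertible on $(V_k,\tn{\,\cdot\,}_{k,y})$ for $|\nu+1|\le\varrho_0$, with inverse bounded uniformly in $k$, $y$ and $\nu$.
\end{lemma}
\begin{proof}
We omit the indices $k,y$ and write $R=R_{t_k}$. The constants in this proof do not depend on $\varepsilon$. By a Neumann series it suffices to treat $\nu=-1$. The operator $S:=1-2\Pi$ is a unitary involution and $T(-1)=J^\dagger J+S$. If $W:=1+JSJ^\dagger$ is invertible on $H_k$, then
\[
T(-1)^{-1}=S-SJ^\dagger W^{-1}JS.
\]
So it is enough to show that $\norm h^2\lesssim\ip{Wh}h$ for $h\in H_k$.

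Write $J^\dagger h=(u,u')$. By the definition of the adjoint,
\begin{equation}\label{eq:adjoint}
\ip hg=\ip ug+\ip{\Gamma u}{\Gamma g},\qquad g\in\mathcal D_k,
\end{equation}
and likewise $\ip h{u'}=\norm{u'}^2+\norm{\Gamma'u'}^2$. Hence
\begin{align*}
\ip{Wh}h&=\norm h^2+\norm u^2+\norm{\Gamma u}^2-\norm{u'}^2-\norm{\Gamma'u'}^2\\
&=\norm u^2+\norm{\Gamma u}^2+\norm{h-u'}^2+\norm{\Gamma'u'}^2=:\Delta^2.
\end{align*}
Let $P(z):=z^MP_0(z)$. By \eqref{eq:Bezout} for $R^*$,
\[
\norm{h-P(R^*)h}\lesssim\norm{h-u'}+\norm{\Gamma'u'}\lesssim\Delta.
\]
As $P(R)$ maps $H_k$ boundedly into $\mathcal D_k$, \eqref{eq:adjoint} gives $\norm{P(R^\dagger)h}\lesssim\Delta$. Finally, let $e^{2\varphi}=w_k(\,\cdot\,-y)$. Multiplication by $e^\varphi$ is unitary from $H_k$ onto $L_2$ and carries $R^\dagger-R^*$ to $e^{-\varphi}R^*e^\varphi-e^\varphi R^*e^{-\varphi}$. So Lemma~\ref{lem:Davies} gives $\norm{R^\dagger-R^*}\lesssim\varepsilon$, and thus $\norm{P(R^\dagger)-P(R^*)}\lesssim\varepsilon$. Altogether $\norm h\lesssim\Delta+\varepsilon\norm h$, and the last term can be absorbed for small $\varepsilon$.
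\end{proof}

From now on $\varepsilon$ is fixed. The next two lemmas are the places where $r>2$ and Definition~\ref{def:L}(b) are used.

\begin{lemma}\label{lem:maximal}
There is a constant $C_0$ such that, for all $k$, $y$ and $U\in V_k$,
\[
\E_{k,y}\sup_{j\ge k}\tn U_{j,Y_j}^2\le C_0\tn U_{k,y}^2.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:martingale}, $\E_{k,y}[U]_{j,Y_j}^2=8^{-2mM(j-k)}[U]_{k,y}^2$, which is summable over $j\ge k$. By symmetry it remains to treat $\sup_{j>k}\norm u_{j,Y_j}^2$ for $u\in\mathcal D_k$.

Write $t=t_k$ and $u=Rv$ as in \eqref{eq:uRv}. Given $y'\in\R^d$, put $\varphi:=-\varepsilon\rho(\,\cdot\,-y')/t$. As $r\le8$, we have $w_{k+1}(\,\cdot\,-y')\lesssim t^{-Q}e^{r\varphi}$. Doob's inequality in $L_{r/2}$ for the martingale \eqref{eq:martingale}, followed by Lemma~\ref{lem:Davies}, gives
\begin{align*}
\E_{k+1,y'}\sup_{j>k}\norm u_{j,Y_j}^2&\lesssim\Big(\int|u(x)|^rw_{k+1}(x-y')\ud x\Big)^{2/r}\lesssim t^{-2Q/r}\norm{e^\varphi Rv}_r^2\\
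&\lesssim t^{-Q}\int|v(x)|^2e^{-2\varepsilon\rho(x-y')/t}\ud x.
\end{align*}
We integrate in $y'$ against $\pi_k(y'-y)\le e^{\varepsilon\rho(x-y')/t}\pi_k(x-y)$. By \eqref{eq:w}, the result is at most a constant times $\norm v_{k,y}^2\lesssim\tn U_{k,y}^2$.
\end{proof}

\begin{lemma}\label{lem:compact}
There is $n_0\in\N$ such that, whenever $\rho(y-y')\le t_k/\varepsilon$,
\[
\tn U_{k+1,y'}^2\le C_1\tn U_{k,y}^2\quad\text{for all }U\in V_k,
\]
and $\tn U_{k+1,y'}^2\le\frac18\tn U_{k,y}^2$ for all $U$ in a subspace of $V_k$ of codimension at most $n_0$.
\end{lemma}
\begin{proof}
The first estimate follows from \eqref{eq:short}. Together with \eqref{eq:M}, the latter also gives $[U]_{k+1,y'}^2\le\frac1{16}[U]_{k,y}^2$. We claim that, for each $\eta>0$, the operator
\[
R=R_{t_k}:(H_k,\norm{\,\cdot\,}_{k,y})\longrightarrow(H_{k+1},\norm{\,\cdot\,}_{k+1,y'})
\]
is within $\eta$ of an operator $F$ whose rank is bounded in terms of $\eta$ only. Granting this, $\norm u_{k+1,y'}\lesssim\eta\tn U_{k,y}$ whenever $Fv=0$, with $v$ from \eqref{eq:uRv}. The same applies to $u'$, and the lemma follows by taking $\eta$ small.

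To prove the claim, let $B_i=B(x_i,t_k)$ be the grid at scale $t_k$, and put $d_i:=\rho(x_i-y)/t_k$ and $d_{ij}:=\rho(x_i-x_j)/t_k$. By \eqref{eq:w},
\[
w_{k+1}(\,\cdot\,-y')\lesssim t_k^{-Q}e^{-8\varepsilon d_i}\ \text{ on }B_i,\qquad w_k(\,\cdot\,-y)\gtrsim t_k^{-Q}e^{-\varepsilon d_j}\ \text{ on }B_j.
\]
Between the two weighted spaces, $1_{B_i}R1_{B_j}$ therefore has norm at most a constant times
\[
e^{-4\varepsilon d_i+\varepsilon d_j/2-\kappa d_{ij}}\le e^{-3\varepsilon d_i-\kappa d_{ij}/2}.
\]
So the blocks with $d_i+d_{ij}>L$ contribute at most $\eta/2$ if $L=L(\eta)$ is large. The number of remaining blocks is bounded in terms of $L$, and on the balls involved both weights are comparable to $t_k^{-Q}$. Definition~\ref{def:L}(b) applies to each of them.
\end{proof}

We now fix an integer $n\ge(8C_1)^{n_0}$. For a linear map $\bU:\C^n\to V_k$, let $\lambda_1\ge\ldots\ge\lambda_n$ be the eigenvalues of the quadratic form $\zeta\mapsto\tn{\bU\zeta}_{k,y}^2$. For $l\in\{1,\ldots,n\}$ put
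\begin{equation}\label{eq:KyFan}
s^l_{k,y}(\bU):=\Big(\sum_{i=l}^n\lambda_i\Big)^{1/2}=\min_P\tn{\bU P}_{k,y},
\end{equation}
where, by Ky Fan's principle, $P$ runs through the orthogonal projections of rank $n-l+1$. The supermartingale property of the norms gives
\begin{equation}\label{eq:super}
\E_{k,y}\,s^l_{k+1,Y_{k+1}}(\bU)^2\le s^l_{k,y}(\bU)^2.
\end{equation}
So the expected decrease
\[
\theta^l_{k,y}(\bU):=s^l_{k,y}(\bU)-\E_{k,y}\,s^l_{k+1,Y_{k+1}}(\bU)
\]
satisfies $0\le\theta^l_{k,y}\le s^l_{k,y}$. With respect to $\tn{\,\cdot\,}_{k,y}$, the function $s^l_{k,y}$ is $1$-Lipschitz by \eqref{eq:KyFan}, and hence $\theta^l_{k,y}$ is $2$-Lipschitz.

\begin{lemma}\label{lem:frozen}
There is $c_0>0$ such that the following holds for all $k$, $y$ and all linear $\bU:\C^n\to V_k$.
\begin{enumerate}[(i)]
\item There is $l\in\{1,\ldots,n\}$ with $\theta^l_{k,y}(\bU)\ge c_0\,s^l_{k,y}(\bU)$.
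\item For every $l$ we have $\E_{k,y}\sum_{j\ge k}\theta^l_{j,Y_j}(\bU)^2\le C_0\,s^l_{k,y}(\bU)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $s^l_j=s^l_{j,Y_j}(\bU)$ and $\theta^l_j=\theta^l_{j,Y_j}(\bU)$.

(i) The event $\rho(Y_{k+1}-y)\le t_k/\varepsilon$ has a probability $c>0$ that only depends on $Q$. On this event, Lemmas \ref{lem:compact} and \ref{lem:eigen} provide an $l$ with $s^l_{k+1}\le\frac12s^l_k$. So for one fixed $l$ this inequality has probability at least $c/n$. By \eqref{eq:super},
\[
2s^l_k\theta^l_k\ge\E_{k,y}(s^l_k-s^l_{k+1})^2\ge\frac c{4n}(s^l_k)^2,
\]
and we can take $c_0=c/(8n)$.

(ii) We drop the index $l$ and put $s_j^*:=\max_{k\le i\le j}s_i$. Summation by parts gives
\[
\sum_{j=k}^Ks_j^*(s_j-s_{j+1})\le s_k^2+\sum_{j=k+1}^Ks_j(s_j^*-s_{j-1}^*)\le(s_K^*)^2.
\]
Let $P$ attain the minimum in \eqref{eq:KyFan} at $(k,y)$. By Lemma~\ref{lem:maximal},
\[
\E_{k,y}(s_K^*)^2\le\E_{k,y}\sup_{j\ge k}\tn{\bU P}_{j,Y_j}^2\le C_0s_k^2.
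\]
It remains to note that $\E_{k,y}\,s_j^*(s_j-s_{j+1})=\E_{k,y}\,s_j^*\theta_j\ge\E_{k,y}\,\theta_j^2$.
\end{proof}

\subsection{Proofs of the results in Section~\ref{subsec:results}}

\begin{proof}[Proof of Proposition~\ref{prop:convex}]
We omit $\nu$ from the notation. Since $T_{k,y}(\nu)\ge1$, expanding around the minimizer gives
\begin{equation}\label{eq:convexity}
\mathcal E_{k,y}(U)\ge\beta_k(y)+\tn{U-U_{k,y}}_{k,y}^2,\qquad U\in V_k.
\end{equation}
By \eqref{eq:martingale} and $8^{-2mM}\le\frac12$,
\begin{equation}\label{eq:energy}
\E_{k,y}\,\mathcal E_{k+1,Y_{k+1}}(U)\le\mathcal E_{k,y}(U)-\tfrac12[U]_{k,y}^2,\qquad U\in V_k.
\end{equation}
Taking $U=U_{k,y}$ and using \eqref{eq:convexity} at level $k+1$, we find
\[
\tfrac12e_k(y)\le\beta_k(y)-\E_{k,y}\,\beta_{k+1}(Y_{k+1}).
\]
After integration in $y$ the right-hand side telescopes. As $0\le\beta_k(y)\le\norm f_{k,y}^2$, the first assertion follows from \eqref{eq:martingale}.

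By \eqref{eq:energy}, $(\mathcal E_{j,Y_j}(U))_{j\ge k}$ is a supermartingale for fixed $U\in V_k$. Conditioning on $\mathcal F_\sigma$ and using optional stopping, we get $\E_{0,y}\,\mathcal E_{\tau,Y_\tau}(U_{\sigma,Y_\sigma})\le\E_{0,y}\,\beta_\sigma(Y_\sigma)$. Together with \eqref{eq:convexity} at time $\tau$, this is \eqref{eq:stopping}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dependence}]
Let $n$ be as fixed above. Start the walk at $Y_0=y$, and abbreviate $\E=\E_{0,y}$, $\bU_k=\bU_{k,Y_k}$, $s^l_k=s^l_{k,Y_k}$, $\theta^l_k=\theta^l_{k,Y_k}$ and $\tn{\,\cdot\,}_k=\tn{\,\cdot\,}_{k,Y_k}$. Put $\beta_k:=\sum_{\nu=1}^n\beta^\nu_k(Y_k)$. This is a nonnegative supermartingale with $\tn{\bU_k}_k^2\le\beta_k$ and $\beta_0\le n\norm f_{0,y}^2$.

Fix $l$ and $K\in\N_1$. Call a time $k<K$ \emph{$l$-critical} if $\theta^l_k(\bU_k)\ge c_0s^l_k(\bU_k)$. This condition only depends on $k$ and $Y_k$. For $i\ge1$, let $\tau_i$ be the $i$-th $l$-critical time, or $\tau_i:=K$ if there is none. For $i\le0$, let $\tau_i:=0$. These are stopping times. Put
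\[
x_i:=\E\big(s^l_{\tau_i}(\bU_{\tau_i})^2\,1_{\{\tau_i<K\}}\big),\qquad X:=\sum_{i\ge1}x_i.
\]
Then $x_i\le\beta_0$ for all $i$, and $x_i=0$ for $i>K$. In particular, $X<\infty$.

We compare $\bU_{\tau_i}$ with the map frozen at an earlier time $\tau_j$. For $i\ge1$ and $j<i$, on the event $\{\tau_i<K\}\subset\{\tau_j<K\}$,
\[
c_0\,s^l_{\tau_i}(\bU_{\tau_i})\le\theta^l_{\tau_i}(\bU_{\tau_i})\le\theta^l_{\tau_i}(\bU_{\tau_j})+2\tn{\bU_{\tau_i}-\bU_{\tau_j}}_{\tau_i}.
\]
Let $L\in\N_1$. We square, take expectations and sum over the $i\ge1$ with $j<i\le j+L$. The corresponding times $\tau_i<K$ are distinct, so Lemma~\ref{lem:frozen}(ii), applied conditionally on $\mathcal F_{\tau_j}$, bounds the first terms. The second terms are bounded by \eqref{eq:stopping}. This gives
\[
c_0^2\sum_{\substack{j<i\le j+L\\ i\ge1}}x_i\le2C_0x_j+8L\,\E(\beta_{\tau_j}-\beta_{\tau_{j+L}}).
\]
Now sum over $j\ge1-L$. On the left each $x_i$, $i\ge1$, occurs exactly $L$ times, so
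\[
c_0^2LX\le2C_0(X+L\beta_0)+8L^2\beta_0.
\]
Choosing $L\ge4C_0/c_0^2$, we obtain $X\lesssim\beta_0$, uniformly in $K$.

By Lemma~\ref{lem:frozen}(i), every $k<K$ is $l$-critical for some $l$. Moreover, $\mu_k(Y_k)=s^n_k(\bU_k)\le s^l_k(\bU_k)$. Summing over $l$ and letting $K\to\infty$, we arrive at
\[
\sum_{k=0}^\infty\E_{0,y}\,\mu_k(Y_k)^2\lesssim\norm f_{0,y}^2.
\]
Since the walk preserves the Lebesgue measure, integration in $y$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:interpolation}]
We first show that to each unit vector $\zeta\in\C^n$ one can associate $\tilde\zeta\in\C^n$, not depending on $k$ and $y$, such that $|\tilde\zeta|\lesssim1$ and
\begin{equation}\label{eq:interpolation}
\tn{U_{k,y}(-1)-\bU_{k,y}\tilde\zeta}_{k,y}\lesssim\tn{\bU_{k,y}\zeta}_{k,y},\qquad k\in\N,\ y\in\R^d.
\end{equation}
Omitting $k,y$, we have for $|z+1|\le\varrho_0$ and $\nu\in\{1,\ldots,n\}$ that
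\[
T(z)(U(z)-U(\nu))=(T(\nu)-T(z))U(\nu)=(\nu-z)\Pi U(\nu).
\]
Multiply by $\zeta_\nu/(\nu-z)$ and sum over $\nu$. With $h_\zeta(z):=\sum_\nu\zeta_\nu/(\nu-z)$ this gives
\begin{equation}\label{eq:rational}
h_\zeta(z)U(z)=\sum_{\nu=1}^n\frac{\zeta_\nu}{\nu-z}U(\nu)+T(z)^{-1}\Pi\,\bU\zeta.
\end{equation}
The rational function $h_\zeta$ is not identically zero, so it has no zeros on some circle $|z+1|=\varrho$ with $0<\varrho<\varrho_0$. On the same circle, $|h_{\zeta'}|$ is bounded away from zero for all $\zeta'$ near $\zeta$. By compactness of the unit sphere we can thus choose the circles so that $|h_\zeta|\ge c>0$ on them, with $c$ depending only on $n$ and $\varrho_0$. Divide \eqref{eq:rational} by $h_\zeta(z)$ and average over the circle. As $U(z)$ is holomorphic, its average is $U(-1)$. So Lemma~\ref{lem:inverse} yields \eqref{eq:interpolation}, with $\tilde\zeta_\nu$ the average of $\zeta_\nu/((\nu-z)h_\zeta(z))$.

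Now fix $k,y$, choose $\zeta$ with $\tn{\bU_{k,y}\zeta}_{k,y}=\mu_k(y)$, and put $Z:=U_{k,y}(-1)-\bU_{k,y}\tilde\zeta$. Then $\tn Z_{k,y}\lesssim\mu_k(y)$, which gives the required bound for $[U_{k,y}(-1)]_{k,y}^2$. Using \eqref{eq:interpolation} at $(k+1,y')$ with the same $\zeta$, we also get
\begin{multline*}
\tn{U_{k+1,y'}(-1)-U_{k,y}(-1)}_{k+1,y'}\\
\lesssim\tn{\bU_{k+1,y'}-\bU_{k,y}}_{k+1,y'}+\tn{\bU_{k,y}\zeta}_{k+1,y'}+\tn Z_{k+1,y'}.
\end{multline*}
Square this and integrate against $\pi_k(y'-y)\ud y'$. The first term contributes at most $\sum_\nu e^\nu_k(y)$. By the supermartingale property, the other two contribute $\lesssim\mu_k(y)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:QE}]
Write $U_{k,y}(-1)=(u_{k,y},u'_{k,y})$ and $E_k:=\int e_k^{-1}(y)\ud y$. Propositions \ref{prop:convex}, \ref{prop:dependence} and \ref{prop:interpolation} give $\sum_kE_k\lesssim\norm f_2^2$. We patch the local solutions together by setting
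\[
\bar u_k(x):=\int w_k(x-y)u_{k,y}(x)\ud y,\qquad g_k(x):=\int w_k(x-y)(\Gamma'_ku'_{k,y})(x)\ud y.
\]
By Lemma~\ref{lem:inverse}, $\tn{U_{k,y}(-1)}_{k,y}\lesssim\norm f_{k,y}$. So Jensen's inequality shows that $\bar u_k\in L_2$ and $\norm{g_k}_2^2\le E_k$. Let $\psi_k:=\psi(t_k^mA)=R_{t_k}^M(1-R_{t_k})^M$. We estimate $\psi_k(f-\bar u_{k+1})$ and $\psi_k\bar u_{k+1}$ separately.

Pairing the equation $T_{k,y}(-1)U_{k,y}(-1)=J^\dagger f$ with $(0,v)$, where $v\in\Dom(A^{*M})$, gives
\[
\ip{u_{k,y}-f}v_{k,y}=\ip{\Gamma_k'u'_{k,y}}{\Gamma_k'v}_{k,y}.
\]
Integration in $y$ turns this into the unweighted identity $\ip{\bar u_k-f}v=\ip{g_k}{\Gamma_k'v}$. We use it at level $k+1$ with $v=\psi_k^*h$, $h\in L_2$. Since $\Gamma'_{k+1}\psi_k^*=8^{-mM}(1-R_{t_k}^*)^{2M}$ is uniformly bounded on $L_2$,
\begin{equation}\label{eq:first}
\norm{\psi_k(f-\bar u_{k+1})}_2^2\lesssim\norm{g_{k+1}}_2^2\le E_{k+1}.
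\end{equation}

For the second term, note that by \eqref{eq:pi} and \eqref{eq:w},
\[
\int\frac{w_{k+1}(x-y')}{\pi_k(y'-y)}\ud y'\le\frac{2^Q}{\pi_k(x-y)}\le\frac{4^Q}{w_k(x-y)}.
\]
The Cauchy--Schwarz inequality therefore gives
\begin{multline*}
w_k(x-y)\,|\bar u_{k+1}(x)-u_{k,y}(x)|^2\\
\le4^Q\int|u_{k+1,y'}(x)-u_{k,y}(x)|^2\,w_{k+1}(x-y')\,\pi_k(y'-y)\ud y',
\end{multline*}
so that $\norm{\bar u_{k+1}-u_{k,y}}_{k,y}^2\le4^Qe_k^{-1}(y)$. As $\psi_ku_{k,y}=R_{t_k}^{2M}\Gamma_ku_{k,y}$, it follows that
\[
\norm{\psi_k\bar u_{k+1}}_{k,y}^2\lesssim\norm{\bar u_{k+1}-u_{k,y}}_{k,y}^2+\norm{\Gamma_ku_{k,y}}_{k,y}^2\lesssim e_k^{-1}(y).
\]
Integrating in $y$, we find $\norm{\psi_k\bar u_{k+1}}_2^2\lesssim E_k$. Combined with \eqref{eq:first}, this yields
\[
\sum_{k=0}^\infty\norm{\psi(8^{-km}t_0^mA)f}_2^2\lesssim\norm f_2^2,
\]
uniformly in $t_0$. Integrating against $\mathrm dt_0/t_0$ over $[t/8,t]$ and letting $t\to\infty$, we obtain \eqref{eq:QE}.
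\end{proof}

\section{Functional Calculus}\label{sec:FC}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Every $A\in\mathcal L(\vec a,m)$ has a bounded $H^\infty$-calculus on $L_p$ for all $p$ in a neighbourhood of $2$. More precisely, let $1\le p_0<2<q_0\le\infty$. Suppose that, for some $n\in\N_1$, $(R_t^n)_t$ satisfies $L_2$-$L_{q_0}$ and $((R_t^*)^n)_t$ satisfies $L_2$-$L_{p_0'}$ off-diagonal bounds. Then $A$ has a bounded $H^\infty$-calculus on $L_p$ for all $p\in(p_0,q_0)$.
\end{theorem}
\begin{proof}
Theorem~\ref{thm:QE} applies to $A$ and to $A^*$, so Lemma~\ref{lem:McIntosh} gives the case $p=2$. For $p>2$ use Proposition~\ref{prop:extrapolation}. For $p<2$ apply it to $A^*$ and take adjoints.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro:Gauss}]
By Example~\ref{ex:Gauss} with $\vec a=(1,\ldots,1)$, Theorem~\ref{thm:main} applies with $p_0=1$ and $q_0=\infty$.
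\end{proof}

\begin{remark}
Theorem~\ref{thm:intro:Gauss} fails when $\C^N$ is replaced by $\ell_2$. Let $-A_0$ generate a bounded analytic semigroup on $\ell_2$, where $A_0$ has no bounded $H^\infty$-calculus of any angle (see \cite{Fac14}). The semigroup generated by $\Delta-A_0$ on $L_2(\R^d;\ell_2)$ satisfies Gaussian bounds in operator norm. But $\phi(-\Delta+A_0)$ is the Fourier multiplier with symbol $\phi(|\xi|^2+A_0)$, so its norm is at least $\norm{\phi(A_0)}$. In this example Definition~\ref{def:L}(a) holds and (b) does not.
\end{remark}

Let us turn to differential operators. For the rest of this section we are in the setting of Theorem~\ref{thm:intro:BVP}, with $\vec a=(1,\ldots,1)$, or in that of Theorem~\ref{thm:intro:Rd}. Put
\[
\norm u_{W_{p,t}}:=\norm u_p+t^m\norm u_{W_p^{m,\vec a}},\qquad p\in(1,\infty),\ t>0.
\]
The classical interpolation and embedding inequalities (see \cite{BIN78}) read
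\begin{align}
t^s\norm{\partial^\beta u}_p&\lesssim\norm u_{W_{p,t}},&&\vec a\cdot\beta\le s\le m,\label{eq:intermediate}\\
t^{Q/p-Q/q}\norm u_q&\lesssim\norm u_{W_{p,t}},&&0\le1/p-1/q<m/Q.\label{eq:Sobolev}
\end{align}
For $\eta\in\C^d$ we write $e_\eta(x):=e^{\eta\cdot x}$ and $\mathcal A_\eta:=e_\eta\mathcal Ae_{-\eta}$. Then $\mathcal A_\eta-\mathcal A$ is a linear combination of terms $c_\alpha\eta^{\alpha-\beta}\partial^\beta$ with $\beta\le\alpha$, $\beta\ne\alpha$. So \eqref{eq:intermediate} with $s=m-\vec a\cdot(\alpha-\beta)$ gives
\begin{equation}\label{eq:perturbation}
t^m\norm{(\mathcal A_\eta-\mathcal A)u}_p\lesssim\gamma\norm u_{W_{p,t}}\qquad\text{if }|\delta_t\eta|\le\gamma\le1.
\end{equation}

\begin{lemma}\label{lem:criterion}
Let $A$ be sectorial on $L_2$ and let $I\subset(1,\infty)$ be an open interval containing $2$. Suppose that for each $p\in I$ there is $\gamma>0$ such that
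\begin{equation}\label{eq:criterion}
\norm{e_\eta R_tf}_{W_{p,t}}\lesssim\norm{e_\eta f}_p
\end{equation}
for all $t>0$, all $\eta\in\R^d$ with $|\delta_t\eta|\le\gamma$ and all bounded $f$ of bounded support. Then $A\in\mathcal L(\vec a,m)$, and $A$ has a bounded $H^\infty$-calculus on $L_p$ for all $p\in I$.
\end{lemma}
\begin{proof}
Let $p\le q$ lie in $I$ and $1/p-1/q<nm/Q$. Applying \eqref{eq:criterion} and \eqref{eq:Sobolev} $n$ times, we find $\gamma>0$ such that
\[
\norm{e_\eta R_t^ne_{-\eta}}_{p\to q}\lesssim t^{Q/q-Q/p},\qquad|\delta_t\eta|\le\gamma.
\]
Given $x,y$, choose $j$ with $|x_j-y_j|=\rho(x-y)^{a_j}$. Then $|x_j-y_j|t^{-a_j}\ge\rho(x-y)/t-1$. Taking for $\eta$ the $j$-th unit vector times $\pm\gamma t^{-a_j}$, we get
\[
\norm{1_{B(x,t)}R_t^n1_{B(y,t)}}_{p\to q}\lesssim t^{Q/q-Q/p}e^{-\gamma\rho(x-y)/t}.
\]
With $p=2$, and by duality with $q=2$, this gives Definition~\ref{def:L}(a) and the off-diagonal bounds in Theorem~\ref{thm:main} for all $p_0,q_0\in I$.

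It remains to check Definition~\ref{def:L}(b). Let $\norm f_2\le1$. Extend $R_tf$ to a function $u$ on $\R^d$ by a linear extension operator that is bounded for both the $L_2$- and the $W_2^{m,\vec a}$-norm. By \eqref{eq:criterion} with $\eta=0$ and \eqref{eq:intermediate}, the functions $t^{Q/2}u(x+\delta_t\,\cdot\,)$ are bounded in $W_2^{m,\vec a}(\R^d;\C^N)$, uniformly in $x$ and $t$. The restriction from this space to $L_2(B(0,1);\C^N)$ is a fixed compact operator, and its finite rank approximations give (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro:BVP}]
By $(\mathrm E_p)$ with $g_j=0$, the realizations of $\mathcal A$ are sectorial. Their resolvents are consistent, by uniqueness and the boundedness of $\Omega$. Let $A$ be the realization in $L_2$. We verify \eqref{eq:criterion}.

Let $|\delta_t\eta|\le\gamma\le1$. The function $v:=e_\eta R_tf\in W_p^m$ solves
\[
v+t^m\mathcal Av=e_\eta f+t^m(\mathcal A-\mathcal A_\eta)v\ \text{ in }\Omega,\qquad\mathcal B_jv=g_j\ \text{ on }\partial\Omega,
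\]
where $g_j:=(\mathcal B_j-e_\eta\mathcal B_je_{-\eta})v$. This $g_j$ is a linear combination of terms $b_{j\alpha}\eta^{\alpha-\beta}\partial^\beta v$ with $\beta\le\alpha$ and $|\beta|<|\alpha|\le m_j$. So \eqref{eq:intermediate}, with $s=m_j-|\alpha-\beta|$ and with $s=m-|\alpha-\beta|$, gives
\[
t^{m_j}\norm{g_j}_p+t^m\norm{g_j}_{W_p^{m-m_j}}\lesssim\gamma\norm v_{W_{p,t}}.
\]
By $(\mathrm E_p)$ with $\lambda=t^{-m}$ and \eqref{eq:perturbation}, $\norm v_{W_{p,t}}\lesssim\norm{e_\eta f}_p+\gamma\norm v_{W_{p,t}}$. For small $\gamma$ this is \eqref{eq:criterion}, and Lemma~\ref{lem:criterion} applies.
\end{proof}

\begin{example}\label{ex:DHP}
Let $m$ be even and let $\Omega$ be a bounded $C^m$-domain. Assume that $c_\alpha\in C(\overline\Omega)$ for $|\alpha|=m$ and that $b_{j\alpha}\in C^{m-m_j}(\overline\Omega)$. Assume that $\mathcal A$ is parameter-elliptic with angle of ellipticity less than $\theta$, and that the Lopatinskii--Shapiro condition holds for $\lambda\in\overline{\Sigma_{\pi-\theta}}$. For each $p\in(1,\infty)$ and all large $\lambda_0$, the problem for $\lambda_0+\mathcal A$ then satisfies $(\mathrm E_p)$, and its realization is sectorial of angle at most $\theta$ (see \cite{ADF97} and \cite[Sections 7 and 8]{DHP03}).

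For a given $p$, the proof of Theorem~\ref{thm:intro:BVP} uses only finitely many exponents, so one shift $\lambda_0$ serves all of them. Hence, for every $p\in(1,\infty)$ and all large $\lambda_0$, the realization of $\lambda_0+\mathcal A$ in $L_p$ has a bounded $H^\infty$-calculus of angle at most $\theta$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:intro:Rd}]
Let $A$ be the realization in $L_2$ and let $\Lambda$ be the Fourier multiplier with symbol $(1+\sum_j\xi_j^{2m/a_j})^{1/2}$. By the Marcinkiewicz multiplier theorem,
\[
\norm u_{W_{p,t}}\eqsim\norm{(1+t^m\Lambda)u}_p,\qquad t>0,\ p\in[\tfrac32,3].
\]
So the operators $(1+t^m\mathcal A)(1+t^m\Lambda)^{-1}$ are uniformly bounded on these $L_p$. They are uniformly invertible on $L_2$, because $A$ is sectorial and $\norm{Au}_2\eqsim\norm u_{W_2^{m,\vec a}}$.

We now use \v Sne\u\i berg's theorem in the quantitative form \cite[Theorem~A.1]{ABES19}. It states that an operator which is bounded on a complex interpolation scale and invertible at an interior point is invertible at nearby points, with consistent inverses. The neighbourhood and the bounds depend only on the point, on the endpoint norms and on the norm of the inverse. We obtain an open interval $I\ni2$ such that $1+t^m\mathcal A:W_{p,t}\to L_p$ is invertible for $p\in I$, uniformly in $t$. In particular, the realization in $L_p$ is sectorial and invertible.

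By \eqref{eq:perturbation}, also $1+t^m\mathcal A_\eta:W_{p,t}\to L_p$ is uniformly invertible for $\eta\in\C^d$ with $|\delta_t\eta|<2\gamma$, if $\gamma$ is small. For bounded $f$ of bounded support, the map
\[
\eta\mapsto e_{-\eta}(1+t^m\mathcal A_\eta)^{-1}(e_\eta f)\in L_{p,\mathrm{loc}}
\]
is holomorphic. It equals $R_tf$ for purely imaginary $\eta$, and hence for all $\eta$. This proves \eqref{eq:criterion}, and Lemma~\ref{lem:criterion} applies.
\end{proof}

\section{An Intersection Representation}\label{sec:IR}

We finally combine Theorem~\ref{thm:intro:Rd} with \eqref{eq:IR}. Points of $\R^n\times\R$ are written as $(x,\tau)$, and all spaces are $\C^N$-valued. Consider
\[
\mathcal P=\partial_\tau+\sum_{|\alpha|\le m}c_\alpha(x,\tau)\partial_x^\alpha,\qquad c_\alpha\in L_\infty(\R^n\times\R;\C^{N\times N}),
\]
and let $P_p$ be its realization in $L_p(\R^n\times\R)$ with domain $W^1_p(\R;L_p(\R^n))\cap L_p(\R;W^m_p(\R^n))$. The hypothesis below is maximal $L_2$-regularity for $\lambda+\mathcal P$, uniformly in $\lambda\ge0$.

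\begin{corollary}\label{cor:IR}
Suppose that $P_2$ is sectorial and invertible. Then, for all $p$ in a neighbourhood of $2$ and all $\vartheta\in(0,1)$,
\[
\Dom(P_p^\vartheta)=F^{m\vartheta,(1,m)}_{(p,p),2}(\R^n\times\R)=H^\vartheta_p(\R;L_p(\R^n))\cap L_p(\R;H_p^{m\vartheta}(\R^n))
\]
with equivalent norms.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:intro:Rd} applies with $\vec a=(1,\ldots,1,m)$. So $P_p$ has bounded imaginary powers, and $\Dom(P_p^\vartheta)=[L_p,W_p^{m,\vec a}]_\vartheta$ by \cite[Theorem~6.6.9]{Haa06}. This is the anisotropic Bessel potential space $\Lambda^{-\vartheta}L_p$, which equals $F^{m\vartheta,(1,m)}_{(p,p),2}$ by the Littlewood--Paley theorem. The second identity is \eqref{eq:IR} with $q=p$ and $r=2$, since $\F^\vartheta_{p,2}(\R;L_p)=H^\vartheta_p(\R;L_p)$ and $F^{m\vartheta}_{p,2}=H^{m\vartheta}_p$ (see \cite[Section~3]{Lin21}).
\end{proof}

\begin{example}
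Corollary~\ref{cor:IR} applies to $\mathcal P=1+\partial_\tau-b(x,\tau)\Delta$ for any bounded measurable $b$ with $\operatorname{Re}b\ge c>0$. Indeed, let $\lambda\ge0$ and $(\lambda+\mathcal P)u=f$. Pairing with $-\Delta u$ gives $c\norm{\Delta u}_2\le\norm f_2$. The equation then gives $(1+\lambda)\norm u_2+\norm{\partial_\tau u}_2\lesssim\norm f_2$, and solvability follows by the method of continuity.
\end{example}

\appendix

\section{An Eigenvalue Inequality}

We write $\lambda_1(G)\ge\ldots\ge\lambda_n(G)$ for the eigenvalues of a Hermitian $n\times n$ matrix $G$.

\begin{lemma}\label{lem:eigen}
Let $C\ge1$, $n_0\in\N$ and $n\ge(8C)^{n_0}$. Let $G,G'$ be positive semidefinite $n\times n$ matrices with $G'\le CG$, and suppose that $\ip{G'\zeta}\zeta\le\frac18\ip{G\zeta}\zeta$ on a subspace of codimension at most $n_0$. Then there is $l\in\{1,\ldots,n\}$ with
\[
\sum_{i=l}^n\lambda_i(G')\le\frac14\sum_{i=l}^n\lambda_i(G).
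\]
\end{lemma}
\begin{proof}
If $G$ is singular, then so is $G'$, and $l=n$ works. Otherwise, the eigenvalues of $S:=G^{-1/2}G'G^{-1/2}$ are at most $C$, and at most $n_0$ of them exceed $\frac18$. Put $G'':=G^{1/2}\max\{S,\frac18\}G^{1/2}$, with the maximum taken in the sense of the spectral theorem. Then $G''\ge G'$ and $G''\ge\frac18G$. So the numbers $r_i:=8\lambda_i(G'')/\lambda_i(G)$ satisfy
\[
r_i\ge1,\qquad\prod_{i=1}^nr_i=\det\max\{8S,1\}\le(8C)^{n_0}\le n.
\]
Hence $\sum_i(r_i-1)\le\prod_ir_i-1<n$.

The partial sums $\sigma_j:=\sum_{i\le j}(r_i-2)$ thus satisfy $\sigma_n<0=\sigma_0$, and they attain their maximum at an index $l-1<n$. Then $\sum_{i=l}^j(r_i-2)\le0$ for all $j\ge l$. As $\lambda_i(G)$ is positive and nonincreasing in $i$, summation by parts gives $\sum_{i\ge l}(r_i-2)\lambda_i(G)\le0$. Therefore
\[
\sum_{i=l}^n\lambda_i(G')\le\sum_{i=l}^n\lambda_i(G'')=\frac18\sum_{i=l}^nr_i\lambda_i(G)\le\frac14\sum_{i=l}^n\lambda_i(G).\qedhere
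\]
\end{proof}

\end{document}
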